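# Absence of ballistic spreading in a nonlinear Schrödinger equation with disorder, at any strength of nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A discrete Anderson nonlinear Schrödinger equation is shown to have no ballistic phase. Almost surely, for every strength of the cubic nonlinearity and every initial state with finite second moment, the second moment is $o(t^2)$ as $t\to+\infty$. The on-site disorder may be arbitrarily weak. One assumption goes beyond the nearest-neighbor model: hopping to further neighbors is random and nonzero, although it may be arbitrarily small and decay at an arbitrarily large exponential rate. We first prove that ballistic transport requires an exponentially localized traveling wave that leaves no radiation behind. This step also holds for the nearest-neighbor model. We then prove that such waves almost surely do not exist, by comparing the entropy of chaotic trajectories with the entropy of the disorder.

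## Introduction

A linear wave in a one-dimensional random medium stays confined to a finite region [1]. Nonlinearity couples the localized modes. Simulations then show a second moment $M_2(t)=\sum_n n^2|\psi_n(t)|^2$ that grows like $t^\alpha$, with $\alpha$ between 0.3 and 0.4 [2,3]. Milovanov and Iomin [4] attributed this growth to percolation of resonances on a Cayley tree. They predicted spreading once the nonlinearity $\beta$ reaches $1/\ln2$, with $\alpha=1/3$ at the threshold and $\alpha=2/5$ far above it. Basko [5] argued for growth slower than any power. Both theories are heuristic.

Rigorous results concern other regimes. Bourgain and Wang [6] bounded $M_2$ by a small power of $t$ when the couplings are weak and the nonlinearity decays in space. Removal of the decay assumption at weak coupling was announced in [7], but recent accounts list the problem as open [9,10]. Localization is known for long finite times at weak coupling [8], most recently for $M_2$ itself [9].

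The closest result on the limit $t\to+\infty$ at fixed nonlinearity is due to De Roeck, Giacomin, Hannani and Huveneers [10]. For chains without linear hopping, they prove that the *peak* of the packet decays more slowly than any power. They regard bounds on the second moment as probably out of reach, because the packet might wander without becoming dilute. The nonlinearity would then never become weak. To our knowledge, the best bound valid for all $\beta$ and all times is the trivial one, $M_2(t)\le Ct^2$.

In this Letter we improve that bound to $o(t^2)$ by treating the wandering packet directly. We assume nothing about the size of $\beta$, about chaos, or about random phases. We do not determine $\alpha$, and we need a small random correction to the hopping.

That a soliton radiates in a random medium is familiar from perturbation theory [11]. The difficulty here is that a chaotic packet might reabsorb all that it emits. We show that chaos offers too few trajectories for this. The argument borrows from concentration-compactness [12], from the monotonicity method of Martel and Merle [13], and from volume-growth bounds on entropy [14].

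## Model

We consider, for $n\in\mathbb Z$,

$$i\dot\psi_n=(H\psi)_n+\beta|\psi_n|^2\psi_n, \tag{1}$$

$$(H\psi)_n=\varepsilon_n\psi_n+V(\psi_{n+1}+\psi_{n-1})+\delta\sum_{|m-n|\ge2}e^{-\mu|n-m|}\xi_{nm}\psi_m . \tag{2}$$

Here $V\ne0$ and $\mu>0$. The energies $\varepsilon_n$ are i.i.d. with a bounded density of compact support. The numbers $\xi_{nm}=\xi_{mn}$ are uniform on $[-1,1]$, independent of each other and of the energies. The model of [2–4] is $\delta=0$. The $\ell^2$ norm is conserved, so solutions are global, and we take $\|\psi\|\le1$. We call $|\psi_n|^2$ the mass at $n$.

Let $U_t=e^{-itH}$. We use localization of the linear problem in the form

$$\mathbb E\sup_t|U_t(n,m)|\le Ce^{-2\gamma|n-m|}\quad\text{for some }0<\gamma\le\mu/4. \tag{3}$$

**Lemma 1.** *For every law of $\varepsilon_n$ as above and all $V,\mu$, there is $\delta_0>0$ such that (3) holds for $|\delta|\le\delta_0$.*

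The proof is standard and is given at the end of the next section.

**Theorem.** *Let $0<|\delta|\le\delta_0$, or more generally let $\delta\ne0$ and assume (3). For almost every $H$, the following holds for all real $\beta$. For every $c>0$,*

$$\lim_{t\to+\infty}\sum_{|n|>ct}|\psi_n(t)|^2=0, \tag{4}$$

*uniformly over initial states in any compact subset of the unit ball of $\ell^2$. Moreover, if $M_2(0)<\infty$, then*

$$\lim_{t\to+\infty}M_2(t)/t^2=0. \tag{5}$$

## Analysis

Write $W=\beta|\psi|^2$. This potential commutes with every real weight $f(n)$, so

$$\frac d{dt}\langle\psi,f\psi\rangle=\langle\psi,i[H,f]\psi\rangle . \tag{6}$$

The right side is at most a constant times the Lipschitz constant of $f$. Let $X$ be the position operator and $\mathcal V_t$ the unitary propagator of $H+W(t)$. The same identity gives

$$\|X\mathcal V_tu\|\le\|Xu\|+Ct\|u\|,\qquad \|e^{\pm\mu X/2}\mathcal V_tu\|\le e^{Ct}\|e^{\pm\mu X/2}u\| .$$

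These bounds also hold for $U_t$. Split $\psi(0)$ into a finitely supported part and a small remainder. The two bounds show that a region $|n|>C't$ contributes $o(t^2)$ to $M_2$. Hence (4) implies (5), and it remains to prove (4).

*Good bonds.* – Let $\Omega$ be the compact space of realizations, with the product topology, and let $\mathsf S$ be the lattice shift. By (3),

$$\Gamma(H)=\sum_{n\le0<m}e^{\gamma(m-n)}\sup_t|U_t(n,m)|$$

is almost surely finite. Fix $K\ge1$ with $\mathbb P(\Gamma\le K)>0$. Call the bond $(j,j+1)$ *good* if $\Gamma(\mathsf S^jH)\le K$.

Let $\varphi(0)=0$, and let $\varphi$ increase by $\gamma/2$ across good bonds and stay constant across the others. By the ergodic theorem, almost surely $\varphi(n)=4an+o(n)$ with a nonrandom $a>0$. Since $U_t$ is a symmetric matrix,

$$|U_t(n,m)|\,e^{|\varphi(n)-\varphi(m)|}\le Ke^{-\gamma|n-m|/2}\quad\text{if }\varphi(n)\ne\varphi(m). \tag{7}$$

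In particular, for every $\theta>0$ and all $t$,

$$|U_t(n,m)|\le C_\theta e^{-a|n-m|+\theta|m|}. \tag{8}$$

**Lemma 2.** *Put $F(z)=e^z/(1+e^{z-A})$, $f=F(\varphi-b)$, $g=F'(\varphi-b)^{1/2}$ and $f_t=U_t^*fU_t$. Uniformly in $A,b,t$,*

$$C^{-1}\|gu\|\le\|gU_tu\|\le C\|gu\|,\qquad|\langle u,(f_t-f)u'\rangle|\le C\|gu\|\,\|gu'\| .$$

*The first pair of bounds also holds with $f^{1/2}$ in place of $g$.*

*Proof.* Both $\ln F$ and $\ln F'$ have Lipschitz constant at most 1. Put $z=|\varphi(n)-\varphi(m)|$. The $(n,m)$ entries of $gU_tg^{-1}-U_t$ and of $g^{-1}[f,U_t]g^{-1}$ vanish if $z=0$. Otherwise they are at most $e^z|U_t(n,m)|$; for the second matrix use $ze^{z/2}\le e^z$. By (7) and Schur's test, both matrices are uniformly bounded. This gives the upper bound on $\|gU_tu\|$, and replacing $t$ by $-t$ gives the lower bound. The same argument applies to $f^{1/2}$. Finally, $f_t-f=U_t^*[f,U_t]$. ∎

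*Traveling waves.* – A solution defined for all real $t$ is a *traveling wave* of speed $v>0$ if it has the following two properties.

**(T1)** For every $\theta>0$, $\;|\psi_n(t)|\le C_\theta e^{-a|n-vt|+\theta|t|}$.

**(T2)** Let $\hat\psi_p(E)=\int e^{iEt}\psi_p(t)\,dt$. There are $c_0>0$ and an open interval $\Delta$, with rational endpoints and positive density-of-states measure, for which the set of sites $\{p:|\hat\psi_p|\ge c_0\text{ on }\Delta\}$ has gaps $o(p)$ as $p\to+\infty$.

Such a wave need not have a fixed shape and may be chaotic. By (T1), it leaves nothing behind.

Call $H^*$ *generic* if the averages of $h(\mathsf S^nH^*)$ over both half-lines converge to $\mathbb Eh$ for every continuous $h$. Almost every realization is generic.

**Proposition 1.** *Assume (3), with $\delta=0$ allowed. Suppose that (4) fails for some $\beta$ and some generic $H^*$. Then every shift-invariant Borel set $\Omega_0$ of full measure contains an $H$ that carries a traveling wave for this $\beta$.*

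**Proposition 2.** *Assume (3) and $\delta\ne0$. For each $\beta$, almost every $H$ carries no traveling wave.*

Together these give (4) for every generic $H^*$ and every $\beta$, and hence the Theorem. The next five steps prove Proposition 1. We shrink $\Omega_0$ so that $\Gamma<\infty$ and $\varphi(n)=4an+o(n)$ hold on it.

*The stationary limit.* – After a reflection if necessary, there are times $T_j\to\infty$ and solutions $\psi^j$ for $H^*$ whose mass beyond $cT_j$ at time $T_j$ is bounded below. Their initial states lie in a compact set.

Consider pairs $(H,u)$ with $0<\|u\|\le1$, with coordinatewise convergence. This space is locally compact. The flow of (1) is continuous on it, by the Arzelà–Ascoli theorem and uniqueness of solutions. Fix a smooth nonzero function $0\le\zeta\le1$ supported in $(0,c)$, and define

$$\nu_j(\Phi)=\frac1{T_j}\int_0^{T_j}\sum_n\zeta(n/T_j)\,\Phi\big(\mathsf S^n(H^*,\psi^j(t))\big)\,dt .$$

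We have $\nu_j(|u_n|^2)\le1$ for every $n$. A subsequence therefore converges, on compactly supported continuous functions, to a Radon measure $\nu$ with $\nu(|u_n|^2)\le1$. A shift in space or time changes $\nu_j(\Phi)$ by $O(1/T_j)$, so $\nu$ is invariant under both.

Let $P$ be the projection on $n>0$, and let $J=\langle u,i[H,P]u\rangle$ be the current. Write $m_n(t)$ for the mass of $\psi^j$ beyond $n$. For continuous $h$ on $\Omega$, (6) gives

$$\nu_j(hJ)=\frac1{T_j}\sum_n\zeta(n/T_j)\,h(\mathsf S^nH^*)\,[m_n(T_j)-m_n(0)] .$$

The terms $m_n(0)$ tend to zero uniformly on the support of $\zeta$. The function $m_n(T_j)$ is monotone in $n$, so along a subsequence it converges as a function of $n/T_j$. Since $H^*$ is generic,

$$\nu_j(hJ)\to q\,\mathbb Eh,\qquad q>0. \tag{9}$$

*Dilute waves carry no current.* – The limit $\nu$ misses the part of the field whose amplitude tends to zero. We show that this part does not contribute to (9). For $\tau>0$ put

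$$A_\tau=\frac1\tau\int_0^\tau(U_s^*PU_s-P)\,ds,\qquad D_\tau=U_\tau^*[P,U_\tau].$$

Their entries are continuous in $H$ and bounded by $C_\tau e^{-\mu(|n|+|m|)/4}$. Along the flow,

$$J=\tau^{-1}\langle u,D_\tau u\rangle+R_\tau-\frac d{dt}\langle u,A_\tau u\rangle,\qquad R_\tau=\langle u,i[W,A_\tau]u\rangle . \tag{10}$$

Multiply (10) by a continuous function of $H$ and integrate. The last term gives zero under $\nu$ and $O(1/T_j)$ under $\nu_j$.

The term $R_\tau$ is continuous and bounded by $C_\tau\sum_ne^{-\mu|n|/4}|u_n|^4$. Outside the compact set $\{\max_{|n|\le N}|u_n|\ge1/N\}$, its integral is small for large $N$, uniformly in $j$. Its $\nu_j$-integral therefore converges to its $\nu$-integral.

For the first term, define $\Gamma_\tau$ like $\Gamma$, with $|U_\tau|$ in place of $\sup_t|U_t|$. This function is continuous, and so is $h_\tau=\max(0,1-\Gamma_\tau/\sqrt\tau)$. Two sites $n,m$ are separated by $|n-m|$ bonds. Hence the sum of $h_\tau|\langle u,D_\tau u\rangle|$ over all shifts is at most

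$$\sqrt\tau\sum_{n,m}|n-m|\,e^{-\gamma|n-m|}\,|(U_\tau u)_n|\,|u_m|\le C\sqrt\tau .$$

The same bound follows for its integral under $\nu_j$, and then under $\nu$. Combining these facts with (9),

$$|\nu(h\,h_\tau J)-q\,\mathbb E(h\,h_\tau)|\le C\tau^{-1/2}\sup|h| .$$

This is a total-variation bound for finite signed measures on $\Omega$, so it extends to bounded Borel $h$. On $\Omega_0$ we have $h_\tau\to1$. Taking $h=1_{\Omega_0}$ gives

$$\nu(1_{\Omega_0}J)=q>0. \tag{11}$$

*Constant speed.* – Let $p(u)$ be the leftmost site at which $|u_n|$ is largest. The set $Y=\{p(u)=0\}$ is a fundamental domain for the shift. The flow followed by recentering therefore preserves the measure $\|u\|^2\nu|_Y$, whose total mass is at most 1.

Equation (11) says that $\int_Y1_{\Omega_0}\mathcal J\,d\nu>0$, where $\mathcal J=\langle u,i[H,X]u\rangle$ is the total current. Consequently some ergodic component $\pi$, carried by $\Omega_0$, has

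$$v:=\pi\big(\mathcal J/\|u\|^2\big)>0 .$$

For $R\ge1$ define a center $y_R(u)$ by $\sum_n f(n)|u_n|^2=0$, where $f(n)=\arctan((n-y_R)/R)$. By (6),

$$\dot y_R=\frac{\langle u,i[H,f]u\rangle}{\sum_nf'(n)|u_n|^2}.$$

This velocity is bounded uniformly in $R$ and $u$, because $|f(n)-f(m)|\le C|n-m|^3\min(f'(n),f'(m))$. As $R\to\infty$ we have $y_R/R\to0$, and so $\dot y_R\to\mathcal J/\|u\|^2$.

By Birkhoff's theorem, $y_R(t)/t\to\pi(\dot y_R)$ as $t\to\pm\infty$. The difference $y_R-y_1$ is stationary, so this limit does not depend on $R$. By dominated convergence it equals $v$.

Given $\kappa>0$, choose a radius such that, with positive probability, the mass outside that radius around $y_1$ is below $\kappa$. This event recurs with positive frequency, so it occurs within $o(|t|)$ of any large time $t$. Apply (6) with a cutoff of width proportional to $|t|$. Since $\kappa$ is arbitrary, $\pi$-almost every solution satisfies

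$$\sum_{|n-vt|\ge\theta|t|}|\psi_n(t)|^2\to0\quad(t\to\pm\infty)\quad\text{for every }\theta>0. \tag{12}$$

*Exponential tails.* – Let $\theta<v/4$. Use the weights of Lemma 2 with $b(t)=4a(vt+2\theta|t|)$, so that $\dot b\ge2av$. Put

$$\bar f=\frac1\tau\int_0^\tau f_s\,ds,\qquad Q(t)=\langle\psi,\bar f\psi\rangle .$$

By Lemma 2, $Q$ is comparable with $\langle\psi,f\psi\rangle$, and

$$\begin{aligned}\dot Q&=\frac1\tau\langle\psi,(f_\tau-f)\psi\rangle+\langle\psi,i[W,\bar f-f]\psi\rangle-\frac{\dot b}\tau\int_0^\tau\|gU_s\psi\|^2ds\\&\le\Big(\frac C\tau-\frac{av}{C}\Big)\|g\psi\|^2+C\|gW\psi\|\,\|g\psi\| .\end{aligned}$$

Fix $\tau$ so large that the bracket is negative.

For $n\ge vt+\theta|t|$, the potential $W$ tends to zero uniformly, by (12). For smaller $n$ and large $|t|$, we have $g^2\le f\le e^{-2a\theta|t|}$. Hence $\dot Q\le Ce^{-2a\theta|t|}$ for $|t|\ge t_0$, while $\dot Q\le CQ$ at all times. The constants and $t_0$ do not depend on $A$.

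Since $f\le e^A$, (12) also gives $Q(t)\to0$ as $t\to-\infty$. Thus $Q$ is bounded uniformly in $t$ and $A$. Letting $A\to\infty$, we find $|\psi_n(t)|^2\le C_\theta e^{b(t)-\varphi(n)}$. The same argument applies to the reflected solution $\bar\psi_{-n}(-t)$. Together they give

$$|\psi_n(t)|^2\le C_\theta\exp\big(8a\theta|t|-|\varphi(n)-4avt|\big).$$

As $\varphi(n)=4an+o(n)$, this proves (T1).

*Spectral content.* – By (T1), $\hat\psi_0$ is analytic near the real axis. It is not identically zero, since $\psi_0(0)\ne0$ on $Y$. The density of states has no atoms [15], so its support is infinite.

There are therefore $c_0$ and $\Delta$ as in (T2) such that, with positive $\pi$-probability, $|\hat\psi_0|\ge c_0$ on $\Delta$. The modulus $|\hat\psi_p|$ does not change under translation in time. Thus, at a set of times of positive frequency, the peak site $p(\psi(t))$ has this property and lies within a bounded distance of $y_1(t)=vt+o(t)$. This gives (T2) and proves Proposition 1. ∎

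*A finite window.* – We turn to Proposition 2. By countability we may fix $c_0$, $\Delta$ and a range of speeds $[v_0,2v_0]$. Choose a continuous function $0\le\chi\le1_\Delta$ with $k:=\mathbb E\,\chi(H)_{00}>0$. For a large integer $L$ set

$$\sigma=\frac k{24},\qquad c=\frac{a\sigma}{2000},\qquad\eta=\frac1{\lceil e^{cL}\rceil},\qquad T=\frac L{v_0},$$

$$r=\Big\lfloor L\min\Big(\frac1{12},\frac c{20\mu}\Big)\Big\rfloor,\qquad D=\Big\lceil\frac{3cL}a\Big\rceil .$$

A small $\theta>0$ is chosen last. Let $\mathcal N_L$ be the set of $H$ for which there are a solution $\psi$ and a speed $v\in[v_0,2v_0]$ with the following properties.

- **(a)** $|\psi_n(t)|\le e^{\theta L-a|n-vt|}$ for all $n$ and $0\le t\le T$.
- **(b)** $|U_t(n,m)|\le e^{\theta L-a|n-m|}$ for all $n,t$ and $0\le m\le L$.
- **(c)** $\sum_{n\in I}\chi(H)_{nn}\ge3kr/4$ for every interval $I\subset[0,L]$ of $r$ sites.
- **(d)** Every interval of length $r$ in $[L/4,3L/4]$ contains a site $p$ such that $\hat\psi^T_p(E):=\int_0^Te^{iEt}\psi_p\,dt$ has modulus at least $c_0/2$ on $\Delta$.

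These conditions are closed, so $\mathcal N_L$ is compact. By (T1), (T2), (8) and the ergodic theorem, almost every $H$ that carries a traveling wave with these parameters lies in $\mathcal N_L$ for all large $L$. It suffices to prove

$$\mathbb P(\mathcal N_L)\le e^{-c\sigma L^2/200}\quad\text{for large }L. \tag{13}$$

Condition on all the disorder except the $N\le L^2$ variables $\xi_{nm}$ with $n,m\in[0,L]$. For each value of these variables in $\mathcal N_L$, select one triple $(H,\psi,v)$.

Below, $x\lesssim y$ means $x\le e^{C\theta L}y$ for large $L$, with $C$ independent of $\theta$ and $L$. We take $\theta$ so small that these factors are negligible compared with $\eta^{-1/100}$ and $e^{a\sigma r/2}$. By (a), the norm of $\psi(t)$ outside the window $|n-vt|\le D-1$ is at most $\eta^2$.

*Chaos acts in few directions.* – Regard $\ell^2$ as a real Hilbert space. The linearization about $\psi$ is

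$$i\dot w=(H+B)w,\qquad Bw=\beta\,(2|\psi|^2w+\psi^2\bar w).$$

Denote its propagator by $\mathcal U(t,s)$. Conservation of mass bounds the operator norm of $B$ by $3|\beta|$ and its trace norm by $6|\beta|$.

**Lemma 3.** *For each $t\le T$ there is a subspace $E_t$, of dimension bounded independently of $L$, such that $\|P^\perp_{E_t}\mathcal U(t,s)\|\lesssim1$ for all $0\le s\le t$. Here $P_{E_t}^\perp$ projects on the orthogonal complement.*

*Proof.* The logarithmic growth rate of a finite-dimensional volume is the trace of the generator compressed to its span. The antisymmetric operator $-iH$ contributes nothing. Thus volumes of every dimension grow by at most $e^{6|\beta|T}$.

It follows that the spectral subspace of $|\mathcal U(t,s)|$ above $e^{\theta L}$ has dimension at most $6|\beta|/(\theta v_0)$. Let $E_t$ be spanned by the images of these subspaces under $\mathcal U(t,s)$, for $s=t,\ t-\theta L,\ t-2\theta L,\dots$. Between these times the propagator has norm at most $e^{3|\beta|\theta L}$. ∎

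*Counting trajectories.* – Cut $[-1,1]^N$ into cubes of side $\eta$. Two Hamiltonians from one cube differ by $O(\eta)$ in norm.

**Lemma 4.** *The triples from one cube can be divided into at most $\eta^{-4D}e^{O(L)}$ cells. Within a cell, the speeds differ by at most $1/T$ and*

$$\sup_{0\le t\le T}\|\psi'(t)-\psi''(t)\|\le\eta^{3/4}.$$

*The constant in $O(L)$ may depend on $\theta$.*

*Proof.* First sort the triples by speed, and by initial state to accuracy $O(\eta)$. Only the $4D+2$ real coordinates with $|n|\le D$ matter. This gives $\eta^{-4D}e^{O(L)}$ cells.

Divide $[0,T]$ into equal steps $[t_i,t_{i+1}]$ with $e^{3|\beta|(t_{i+1}-t_i)}\le\eta^{-1/10}$. The number of steps can be chosen independently of $L$ and $\theta$.

Suppose that the states of a cell differ by $\lesssim\eta$ at time $t_i$. By Gronwall's inequality they differ by at most $\eta^{3/4}$ during the next step. Choose a reference member $\psi$ of the cell. Each difference $w=\psi'-\psi$ solves the linearized equation with a source $O(\eta)+O(\|w\|^2)=O(\eta)$. By Lemma 3,

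$$\|P^\perp_{E_{t_{i+1}}}w(t_{i+1})\|\lesssim\eta .$$

Subdivide the cell according to the component of $w(t_{i+1})$ in $E_{t_{i+1}}$, to accuracy $\eta$. This creates $e^{O(L)}$ subcells, in which the states again differ by $\lesssim\eta$. Induction over the steps completes the proof. ∎

*Radiation left behind.* – Fix a cell and a reference member $(H,\psi,v)$. By (d), choose at least $L/(12r)$ sites $p$ as in that condition, with consecutive distances between $4r$ and $5r$. Behind each of them place the interval $I_p=[p-2r,p-r)$.

For real vectors $x_p$ supported in $I_p$, put

$$x=\sum_px_p,\qquad K_x=\sum_p\big(|x_p\rangle\langle e_p|+|e_p\rangle\langle x_p|\big),$$

where $e_p$ is the unit vector at $p$. This is a change of the hopping between $p$ and $I_p$. Let $w_x$ be the response of the *linear* chain:

$$i\dot w_x=Hw_x+K_x\psi,\qquad w_x(0)=0 .$$

The next lemma says that many such changes deposit radiation while hardly disturbing the moving packet.

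**Lemma 5.** *There is a real space $\mathcal X$ of such vectors $x$, with $\dim\mathcal X\ge\sigma L/12$, on which*

$$\|w_x(T)\|\ge\tfrac14c_0\sqrt k\,\|x\|,\qquad\sup_{0\le t\le T}\|B(t)w_x(t)\|\lesssim e^{-a\sigma r}\|x\| .$$

*Proof.* First take a single site $p$ and $\|x\|=1$. Then $w_x=w^1+w^2$, where

$$w^1(t)=-i\int_0^t\psi_p(s)\,U_{t-s}x\,ds,\qquad w^2(t)=-i\int_0^t\langle x,\psi(s)\rangle\,U_{t-s}e_p\,ds .$$

By (b),

$$|w^1_n|\lesssim e^{-a\,\mathrm{dist}(n,I_p)},\qquad|w^2_n|\lesssim e^{-a|n-p|}.$$

Let $t_p=(p-r/2)/v$. At this time the packet is halfway between $I_p$ and $p$.

Before $t_p$, condition (a) gives $|\psi_p|\lesssim e^{-ar/2}$, so $\|w^1\|\lesssim e^{-ar/2}$. After $t_p$, the packet is at distance at least $r/2$ from $I_p$. In both cases $\|Bw^1\|\lesssim e^{-ar/2}$.

Likewise $\|Bw^2\|\lesssim e^{-ar/2}$ before $t_p$, when the packet is at distance at least $r/2$ from $p$. Impose the conditions

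$$w^2_n(t_p)=0\quad\text{for }|n-p|\le\sigma r .$$

These are at most $4\sigma r+2$ real linear conditions on $x$, and they give $\|w^2(t_p)\|\lesssim e^{-a\sigma r}$. After $t_p$ the source obeys $|\langle x,\psi\rangle|\lesssim e^{-ar/2}$. Therefore $\|w^2(t)\|\lesssim e^{-a\sigma r}$ for all $t\ge t_p$.

For the lower bound, note that $w^1(T)=-iU_T\,\hat\psi^T_p(H)\,x$. The restriction of $\chi(H)$ to $I_p$ is a real symmetric matrix with eigenvalues in $[0,1]$. By (c), at least $kr/4$ of them are no smaller than $k/2$. For unit $x$ in the span of the corresponding eigenvectors, (d) gives

$$\|w^1(T)\|^2\ge\tfrac14c_0^2\,\langle x,\chi(H)x\rangle\ge\tfrac18c_0^2k .$$

After the conditions on $w^2$ are imposed, the remaining dimension is at least $kr/4-4\sigma r-2\ge\sigma r$.

Take the direct sum of these spaces over $p$. The number of sites $p$ is bounded independently of $L$. Up to exponentially small errors, their responses at time $T$ are supported in the disjoint $r/2$-neighborhoods of the intervals $I_p$. Both bounds follow. ∎

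*Fine tuning.* – Let $E$ be spanned by three spaces:

- the space $E_T$ of Lemma 3;
- the vectors supported in the final window $|n-vT|\le D$;
- the image under $\mathcal U(T,0)$ of the vectors supported in $|n|\le D$.

Then $\dim E\le8D+O(1)$. By the choice of $c$, the space $\mathcal X$ contains a subspace $\mathcal X'$ of dimension $d=\lfloor\sigma L/16\rfloor$ on which $w_x(T)\perp E$.

Suppose that two members of the cell satisfy

$$\|H'-H''-K_x\|\le\eta^2\quad\text{with }x\in\mathcal X'.$$

Put $w=\psi'-\psi''$. By Lemma 4, the difference $y=w-w_x$ obeys

$$i\dot y=(H+B)y+Bw_x+O(\eta^{3/2}),\qquad y(0)=w(0).$$

Up to errors $O(\eta^2)$, the vectors $w(0)$ and $w(T)$ are supported in the initial and final windows. Apply $P_E^\perp$ to $w_x(T)=w(T)-y(T)$ and use Duhamel's formula. Lemmas 3 and 5 give

$$\|x\|\lesssim\eta^{3/2}+e^{-a\sigma r}\|x\|,\qquad\text{hence}\qquad\|x\|\lesssim\eta^{3/2}. \tag{14}$$

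Now we use $\delta\ne0$. The operators $K_x$ with $x\in\mathcal X'$ correspond to a $d$-dimensional subspace $\Xi$ of the variables $\xi$. The change of $\xi$ that produces $K_x$ has Euclidean norm at most

$$|\delta|^{-1}e^{2\mu r}\|x\|\le|\delta|^{-1}\eta^{-1/10}\|x\| .$$

Consider the closure of the set of values of $\xi$ in the cell. By (14), each of its slices parallel to $\Xi$ has diameter at most $\eta^{5/4}$. The tolerance $\eta^2$ above is what permits passage to the closure.

The projection of the cube on $\Xi^\perp$ has volume at most $\binom Nd\eta^{N-d}$, by the formula for the volume of a zonotope. By Fubini's theorem, the cell occupies at most a fraction $(2N\eta^{1/4})^d$ of its cube. Summing over the cells of Lemma 4 and averaging over the cubes,

$$\mathbb P(\mathcal N_L)\le\eta^{\,d/4-4D}\,e^{O(L\ln L)} .$$

Here $d/4=\sigma L/64+O(1)$ and $4D=0.006\,\sigma L+O(1)$. This proves (13), Proposition 2 and the Theorem. ∎

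*Linear localization.* – It remains to prove Lemma 1. We follow the finite-volume method of [17]. Fix $\xi$ and $|\delta|\le1$, and average only over the energies. For a finite set $Z\subset\mathbb Z$ and real $E$, let $G_Z=(H_Z-E)^{-1}$, where $H_Z$ is the restriction of $H$ to $Z$. We use three known facts.

1. For $0<s<1$, the average of $|G_Z(x,y)|^s$ over $\varepsilon_x,\varepsilon_y$ is bounded, uniformly in everything else [16,17].
2. For $\delta=0$ and all small $s$, $\mathbb E|G_Z(x,y)|^s\le Ce^{-\lambda|x-y|}$ with $\lambda>0$, uniformly in $Z$ and $E$ [18]. This is stated there for intervals, and $H_Z$ splits into intervals.
3. For any bounded hopping, a bound of the form in fact 2 implies exponential decay of $\mathbb E\sup_t|U_t(x,y)|$. The constants depend on the hopping only through its norm and that bound [17,19].

Take $s<1/4$ so small that fact 2 holds with exponent $2s$. Let $\ell\ge2/(s\mu)$ be an integer and put $\Lambda=Z\cap[x-\ell,x+\ell]$. The resolvent identity, the Cauchy–Schwarz inequality and facts 1 and 2 give

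$$\kappa_u:=\big(\mathbb E|G_\Lambda(x,u)|^{2s}\big)^{1/2}\le Ce^{-\lambda|x-u|/2}+C_\ell|\delta|^s .$$

For $y\in Z\setminus\Lambda$, expand

$$G_Z(x,y)=-\sum_{u\in\Lambda,\ u'\in Z\setminus\Lambda}G_\Lambda(x,u)\,H_{uu'}\,G_Z(u',y).$$

If $u'\ne y$, put $\Lambda'=\Lambda\cup\{u'\}$ and expand again:

$$G_Z(u',y)=-\sum_{z\in\Lambda',\ z'\in Z\setminus\Lambda'}G_Z(u',z)\,H_{zz'}\,G_{Z\setminus\Lambda'}(z',y).$$

The last factor does not depend on the energies in $\Lambda'$. By Cauchy–Schwarz and fact 1, the average of $|G_\Lambda(x,u)G_Z(u',z)|^s$ over those energies is at most $C\kappa_u$. The same bound applies to the terms with $u'=y$.

Let $M<\infty$ be the maximum of $e^{|x-y|/\ell}\,\mathbb E|G_Z(x,y)|^s$ over $x,y$ and all subsets $Z$ of a fixed box. The pairs with $|x-y|\le\ell$ are controlled by fact 1. Therefore

$$\begin{aligned}M&\le C+C(1+M)\max_{x,Z}\sum_{u,u'}\kappa_u|H_{uu'}|^se^{|x-u'|/\ell}\\&\le C+C(1+M)\big(e^{-\lambda\ell/2}+C_\ell|\delta|^s\big).\end{aligned}$$

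In the last step, the nearest-neighbor terms have $|x-u|=\ell$, and all other terms contain a factor $|\delta|^s$. Choose $\ell$ large and then $\delta_0$ small. Then $M$ is bounded independently of the box, of $E$ and of $\xi$. Fact 3 gives (3). ∎

## Summary

We have proved that $M_2(t)=o(t^2)$ for a cubic Anderson chain, almost surely and simultaneously for all strengths of nonlinearity. Whatever happens at the threshold proposed in [4], no value of $\beta$ opens a ballistic phase in this model.

The proof compares two entropies. A packet that crosses $L$ sites at positive speed without loss must cancel the radiation deposited in a number of modes proportional to $L$, each to exponential accuracy. This costs of order $L^2$ in the logarithm of the probability. The choice of initial state recovers only part of that cost. Chaos during the crossing recovers only $O(L)$, because a finite mass makes the linearized nonlinearity trace class.

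Two questions remain open. Our argument gives no rate, so it neither confirms nor excludes the exponents $1/3$ and $2/5$. It also does not settle the strictly nearest-neighbor case $\delta=0$. For that case, Proposition 1 reduces the absence of ballistic transport to the almost sure nonexistence of radiationless traveling waves.
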